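# Convergence of the Guan–Wang flow without local conformal flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guan and Wang proved that their logarithmic $\sigma_k$-flow converges on locally conformally flat manifolds, and asked whether flatness is needed. We prove that for $k=1,2$ the flow converges smoothly on every closed manifold of dimension $n\ge3$, from every admissible metric. For every $k\ge3$ and $n>2k$ we construct a non-stationary periodic solution.

## 1. Introduction

Let $(M^n,g_0)$ be closed and connected, $n\ge3$. A metric $g$ with Schouten tensor $A_g$ is *admissible* if the eigenvalues of $g^{-1}A_g$ lie in $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. Guan and Wang [GW1] introduced the flow
$$\partial_tg=-(\log\sigma_k(g)-\log r_k(g))\,g,\qquad g(0)=g_0,\tag{1}$$
where $\log r_k(g)$ is the mean of $\log\sigma_k(g)$. For admissible, locally conformally flat $g_0$, their 2001 preprint proves global existence, uniform $C^2$ bounds and, if $k\ne n/2$, subconvergence to a metric of constant $\sigma_k$. It ends by asking whether this holds without local conformal flatness.

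**Previous results.**

- On locally conformally flat manifolds, full convergence is now known, including the case $k=n/2$ [GW1, GW2, BV]. Related flows in a larger cone are treated in [GWW].
- On general manifolds, Ge–Wang [GeW] and Sheng–Trudinger–Wang [STW] used modified flows to solve the $\sigma_2$-Yamabe problem. They exclude concentration by working below the energy of the sphere.
- Convergence at arbitrary energy was proved by Brendle [B1, B2] for the classical Yamabe flow, after [SS], and by Gong–Lee–Wei [GLW] for a $Q$-curvature flow.

To my knowledge, convergence of (1) at arbitrary energy on general manifolds was open, even for $k=1$ (compare [LVV]). For $k=2$ and $n\ge27$, the set of stationary solutions can be noncompact [DLW].

**Theorem A.** *Let $g_0$ be admissible. Then (1) has a smooth admissible solution for all $t\ge0$. If $k\in\{1,2\}$, there are an admissible $g_\infty\in[g_0]$ with constant $\sigma_k$ and an $\alpha>0$ such that*
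$$\|g(t)-g_\infty\|_{C^l}\le C_l(1+t)^{-\alpha}\qquad\text{for every }l.$$

**Theorem B.** *Let $k\ge3$ and $n>2k$. On $S^1\times S^3\times S^{n-4}$ there is an admissible, time-periodic solution of (1) whose time slices are mutually isometric and have nonconstant $\sigma_k$.*

Thus the Guan–Wang theorem extends to all closed manifolds **if and only if $k\le2$**. The new results are the convergence in Theorem A and Theorem B; global existence is routine. I do not decide convergence when $k\ge3$ and $n\le2k$.

The overall strategy for Theorem A, a Łojasiewicz–Simon inequality [Si] along bubbling sequences, is Brendle's. The additional difficulty is that ellipticity degenerates between bubbles. We handle it with a Sobolev inequality that is uniform over all admissible metrics (Lemma 2.3), and by gluing bubbles with the comparison principle (Lemma 5.3).

## 2. Preliminaries

### Notation

Unmarked derivatives, distances and integrals refer to $g_0$. Put $g_w=e^{2w}g_0$ and $dv_w=e^{nw}dv_{g_0}$. The Schouten tensor of $g_w$ is
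$$A_w=A_{g_0}-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g_0.$$
Let $f=2(\sigma_k/\binom nk)^{1/k}$, which is concave on $\Gamma_k$, and set
$$P(w)=f(g_0^{-1}A_w),\qquad S=e^{-2w}P,\qquad \phi=\log S,\qquad \mu=S^ke^{nw}=P^ke^{(n-2k)w}.$$
The unit sphere has $S=1$; let $\omega$ be its volume. We write $P_1,S_1$ for the case $k=1$, so that $P\le P_1$. We write $B\succeq B'$ if $B-B'\in\overline\Gamma_k$.

We use the maximum principle in the following form:
$$\text{at a local maximum of }w_1-w_2\text{ with }w_2\text{ admissible, }w_1\text{ is admissible and }P(w_1)\ge P(w_2).\tag{2}$$
For $n>2k$ and admissible functions on $M$, it follows that $\mu(w_1)\le\mu(w_2)$ implies $w_1\le w_2$.

Let $T=T_w$ be the derivative of $B\mapsto f^k(g_w^{-1}B)$ at $A_w$. It is positive definite, $T:A_w=kS^k$, and $T:B\ge kS^{k-1}f(g_w^{-1}B)$ for $B\succeq0$. With $L=(kS^k)^{-1}\,T:\nabla^2_{g_w}$ we have $P'(w)\psi=-PL\psi$.

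For $k\le2$, $T$ is divergence free. So there is a functional $\mathcal E$ with $\mathcal E'(w)\psi=\int\psi\mu(w)$; for $n\ne2k$ we take $\mathcal E=\frac1{n-2k}\int\mu$. The functional $J=\mathcal E-\frac1n\int e^{nw}$ has gradient $\mathcal N(w)=\mu(w)-e^{nw}$, and
$$J''(w)(\psi,\psi)=\int\big[T(d\psi,d\psi)+((n-2k)S^k-n)\psi^2\big]dv_w.\tag{3}$$

Finally, put
$$b_{p,\varepsilon}=\log\frac{2\varepsilon}{\varepsilon^2+d(p,\cdot)^2},\qquad b_*(z)=\log\frac2{1+|z|^2}.$$
The *rescaling* of $w$ at $(p,\varepsilon)$ is $w^\sharp(z)=w(\exp_p\varepsilon z)+\log\varepsilon$.

### Quoted results

**(K1)** For smooth $\rho>0$ and $\delta>0$, the equation $P(v)=\rho e^{-\delta v}$ has a unique admissible solution. Also, $P(v)=\lambda\rho$ has an admissible solution for some constant $\lambda>0$. This is the continuity method of [GW1, §4] and [STW]: (2) bounds $\delta v$, the local estimates of [GW3, Ch] bound the derivatives of $v$, and $\delta\to0$ gives the second statement.

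**(K2)** If $k\le2$ and $n>2k$, there is $Y>0$ with $\int\mu(w)\ge Y(\int e^{nw})^{1-2k/n}$ for all admissible $w$. For $k=2$ see [GeW, STW].

**(K3)** Every admissible solution of $S=1$ on flat $\mathbb R^n$ is $b_*$, up to translation and dilation [LL].

**(K4)** (Brendle [B1, B2]; see also [AS, §3].) For $p$ near any given point and all small $\varepsilon$, there are smooth functions $u=u_{p,\varepsilon}$, continuous in $(p,\varepsilon)$, such that, uniformly in $p$,
$$|u-b_{p,\varepsilon}|\le C,\qquad u^\sharp\to b_*\text{ in }C^\infty_{loc}\text{ as }\varepsilon\to0,\qquad \int S_1(u)e^{nu}\le\omega^{2/n}\Big(\int e^{nu}\Big)^{1-2/n}.$$
In conformal normal coordinates, $e^{(n-2)u/2}$ is the Euclidean bubble plus a correction of relative size $O((\varepsilon+d)^2)$, glued to the Green function at a fixed radius. The correction is linear in a Taylor polynomial of the metric. Continuity and the first two properties are read off from this formula. The third is Brendle's energy estimate. On the round sphere one uses exact bubbles.

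The energy estimate uses the positive mass theorem. For non-spin manifolds of dimension $n\ge8$ we rely on [SY, BW] for that theorem.

**(K5)** Let $k=2$, and suppose $M$ is not conformal to the round sphere. If $n=3$, admissible functions have uniformly bounded oscillation [TW, Theorem A]. If $n=4$, the conformal invariant $\int\mu$ is less than $\omega$ [G], and $\mathcal E$ is bounded below on admissible metrics of unit volume: a critical point exists [CGY], and it minimizes by geodesic convexity [GS, He].

### Three lemmas

Put $a=(n-2k)/(2k)$.

**Lemma 2.1.** *Let $n\ge2k$ and $w=w_2+\chi(w_1-w_2)$, where $0\le\chi'\le1$ and $\chi''\le a\chi'(1-\chi')$. Then $A_w\succeq\chi'A_{w_1}+(1-\chi')A_{w_2}$.*

*Proof.* With $\xi=dw_1-dw_2$, the difference of the two sides is
$$\chi'(1-\chi')\big(\tfrac12|\xi|^2g_0-\xi\otimes\xi\big)-\chi''\xi\otimes\xi.$$
Since $(-\frac{n-k}k,1,\dots,1)\in\partial\Gamma_k$, we have
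$$\tfrac12|\xi|^2g_0-(1+a)\xi\otimes\xi\succeq0.\tag{4}$$
The claim follows. ∎

We use three special cases.

- The admissible functions form a convex set, on which $P$ and $\phi$ are concave. In particular, $\mathcal E$ is monotone on this set.
- For $n>2k$, put $w_1\oplus\dots\oplus w_m=\frac1a\log\sum e^{aw_i}$. This function $w$ satisfies $A_w\succeq\sum e^{a(w_i-w)}A_{w_i}$.
- Let $\min_\iota$ be the regularized minimum given by a smooth concave $\chi$ with $\chi(s)=\min(s,0)$ for $|s|\ge\iota$. It is monotone, satisfies $\min-\iota\le\min_\iota\le\min$, and preserves admissibility and lower bounds for $S$.

**Lemma 2.2.** *Let $n>2k$. For small $\varepsilon$ there are admissible functions $\beta_{p,\varepsilon}$ and $\hat b_{p,\varepsilon}$ such that, with $d=d(p,\cdot)$ and uniform constants,*
$$|\beta_{p,\varepsilon}+\log(\varepsilon+d)|\le C,\qquad|\hat b_{p,\varepsilon}-b_{p,\varepsilon}|\le C,\qquad S(\beta_{p,\varepsilon}),\ S(\hat b_{p,\varepsilon})\ge c.$$
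*For $\beta$ we allow $\varepsilon=0$, on $M\setminus\{p\}$.*

*Proof.* Let $\ell=-\frac12\log(\varepsilon^2+d^2)$ near $p$, extended smoothly with uniform bounds. Near $p$ we have $|d\ell|^2+\varepsilon^2e^{4\ell}=e^{2\ell}$, and
$$A_{\theta\ell}=\theta\varepsilon^2e^{4\ell}g_0+\theta(2-\theta)\big(\tfrac12|d\ell|^2g_0-d\ell\otimes d\ell\big)+O(1).$$
As $(-1,1,\dots,1)\in\Gamma_k$, this gives $A_{\theta\ell}\succeq(c_\theta e^{2\ell}-C)g_0$ for $0<\theta<2$. For a large constant $\Lambda$, the function $\beta^\theta=(\theta\ell)\oplus\Lambda$ therefore has $A\succeq ce^{2\ell}g_0$. Take $\beta=\beta^1$.

Next fix $\theta\in(0,2)$ with $a(2-\theta)\le2$, and put $\hat b=\log\varepsilon+\big((2\ell)\oplus(\beta^\theta+\Lambda')\big)$. The two weights satisfy $p_1\ge c(\Lambda')$ and $p_2e^{2\ell}\ge ce^{a\Lambda'}p_1$. For large $\Lambda'$ the second term absorbs the $O(1)$ error in $A_{2\ell}$. Hence $A_{\hat b}\succeq c\varepsilon^2e^{4\ell}g_0$. ∎

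**Lemma 2.3 (uniform Sobolev inequality).** *Let $k\le2$ and $n>2k$. There is $C=C(g_0)$ such that, for all admissible $w$ and all Lipschitz $\psi$,*
$$\|S^{k-1}\psi^2\|_{L^{n/(n-2)}(g_w)}\le C\,Q_w(\psi),\qquad Q_w(\psi):=\int\big[T(d\psi,d\psi)+S^k\psi^2\big]dv_w.$$

*Proof.* Given smooth $\rho>0$, solve $P(v)=\lambda\rho$ by (K1), and put $\eta=v-w$. The transformation law for $A$ with background $g_w$, together with (4), gives
$$kS^{k-1}e^{-2w}\lambda\rho\le T:A_v\le kS^k-\operatorname{div}_{g_w}(T\,d\eta)-aT(d\eta,d\eta).$$
Multiply by $\psi^2$, integrate by parts and use Cauchy–Schwarz. This yields
$$\lambda\int S^{k-1}\psi^2e^{-2w}\rho\,dv_w\le CQ_w(\psi).$$
By Hölder's inequality and (K2),
$$\lambda\|e^{-2w}\rho\|_{L^{n/2}(g_w)}=\|S(v)\|_{L^{n/2}(g_v)}\ge Y^{1/k}.$$
Since $\rho$ is arbitrary, duality finishes the proof. ∎

## 3. Estimates for the flow

Normalize the volume to $1$ and rescale time by $k/2$. Then (1) reads $w^0_t=-(\phi-\bar\phi)$, where $\bar\phi$ is the mean of $\phi(w^0)$ for $dv_{w^0}$. We work with the autonomous equation
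$$w_t=-\phi(w)=2w-\log P(w),\qquad\text{along which}\qquad\phi_t=L\phi+2\phi.\tag{F}$$
If $w$ solves (F), then $w-\frac1n\log\int e^{nw}$ solves the normalized flow. Spatial rescaling preserves (F) and does not change $t$.

The next estimate is a parabolic version of S. Chen's argument [Ch].

**Lemma 3.1.** *Let $w$ solve (F) on $B_r\times[t_1,t_2]$, with $r$ small. On $B_{r/2}\times[t_1+\tau,t_2]$,*
$$|dw|^2+|\Delta w|\le C_\tau(r^{-2}+\sup P).$$
*For $k\ge2$ the same bound holds for $|\nabla^2w|$. If $w$ and $\phi$ are bounded, all derivatives of $w$ are bounded away from the parabolic boundary.*

*Proof.* Put $u=-w$, $K=\Delta u+|du|^2$, $F^{ij}=\partial\log P/\partial A_{ij}$ and $\mathcal F=\operatorname{tr}F\ge2/P$. Since $\operatorname{tr}A_w>0$, we have $\Delta u\ge\frac{n-2}2|du|^2-C$. For $k\ge2$ we also have $|A_w|\le\operatorname{tr}A_w$. So it suffices to bound $K$ from above.

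Differentiate (F) and use concavity. With $E=C\mathcal F(1+|du|^2+|\nabla^2u|)$,
$$(\partial_t-L)\Delta u\le2\Delta u+2F^{ij}u_{il}u_{jl}-\mathcal F|\nabla^2u|^2+E,$$
$$(\partial_t-L)|du|^2\le4|du|^2-2F^{ij}u_{il}u_{jl}+E.$$
Thus $(\partial_t-L)K\le CK-c\mathcal FK^2$ wherever $K$ is large.

Take a cutoff $\zeta$ with $|\zeta_t|\le C_\tau$ and $|d\zeta|^2/\zeta+|\nabla^2\zeta|\le Cr^{-2}$. At a large maximum of $\zeta K$,
$$c\zeta\mathcal FK^2\le C_\tau K+C\mathcal FK\big(r^{-2}+r^{-1}\sqrt{\zeta K}\big).$$
Dividing by $\mathcal FK$ gives the estimate.

If $w$ and $\phi$ are bounded, the equation is now uniformly parabolic. For $k\ge2$, apply the Evans–Krylov and Schauder estimates. For $k=1$, first apply the Krylov–Safonov estimate to $\phi$, and then the Schauder estimates. ∎

**Lemma 3.2.** *If $w$ solves (F) on $M\times[0,t_2]$ with $t_2\le1$ and $|w|\le\Lambda$, then $|t\phi|\le C(\Lambda)$. Hence at positive times all derivatives are bounded in terms of $\Lambda$ and $t$.*

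*Proof.* Let $Z=e^w$. Expressing $A_{g_0}$ with background $g_w$ gives $LZ\ge Z(F:A_{g_0}-1)$. Also $F:A_{g_0}\ge P(0)/P(w)\ge ce^{-\phi}$. Hence
$$(\partial_t-L)Z\le Z(1-\phi-ce^{-\phi}).$$
Choose $\Lambda'$ with $\Lambda'Z\ge4$. At a maximum of $t\phi+\Lambda'Z$ with $t>0$, we have $0\le(1+2t)\phi+\Lambda'Z(1-\phi)$, so $\phi\le4$. At a minimum of $t\phi-Z$ with $t>0$, we have $0\ge(1+2t+Z)\phi-Z+cZe^{-\phi}$, so $\phi\ge-C$. ∎

By (2), solutions of (F) satisfy $|w|\le Ce^{2t}$. Lemma 3.2 therefore gives global existence for every $k$.

**From here through §6, $k\le2$.**

**Lemma 3.3.** *There is a bounded function $c(t)$ such that $w=w^0+c$ solves (F). Moreover, $J(w(t))$ decreases to a finite limit $J_\infty$, and*
$$-\frac{dJ}{dt}=\mathcal D:=\int(S^k-1)\phi\,dv_w.$$

*Proof.* We need $c'=2c-\bar\phi$, so we put $c(t)=\int_t^\infty e^{2(t-s)}\bar\phi(s)\,ds$.

Suppose first that $n>2k$, or that $n=2k=4$ and $M$ is not the conformal sphere. By (K2) or (K5), $\mathcal E(w^0)$ is bounded below. Put $\mathcal M=\int\mu(w^0)$. Jensen's inequality gives
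$$-\frac d{dt}\mathcal E(w^0)=\int S^k(\phi-\bar\phi)\,dv_{w^0}\ge\mathcal M\big(\tfrac1k\log\mathcal M-\bar\phi\big)\ge0.$$
So $\mathcal M$ is nonincreasing with a positive limit, and $\frac1k\log\mathcal M-\bar\phi\in L^1(0,\infty)$. Thus $c$ and $J(w)$ are bounded.

In the remaining cases $w^0$ is bounded, by (K5) or, on the sphere, by [GW1]. By (2), $(\max w^0)'\le\bar\phi+C$ and $(\min w^0)'\ge\bar\phi-C$. So $|\int_t^s\bar\phi|\le C(1+s-t)$, and integration by parts bounds $c$. Lemma 3.2 then bounds $J(w)$. ∎

From now on $w$ denotes this solution. Its volume is bounded above and below.

**Proposition 3.4.** *If $n\ge2k$, then $\partial_t\log P\le C$ and $\phi\ge-C$. If $n>2k$, then also $\limsup_{t\to\infty}\max_M\phi\le0$.*

*Proof.* **Step 1: an estimate of Aronson–Bénilan type.** Put $q=P_t/P=L\phi$. Since $P$ is concave in $w$ and $w_{tt}=2w_t-q$, we have $P_{tt}\le P'(w)w_{tt}=2P_t+PLq$. That is,
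$$q_t\le Lq+2q-q^2.$$
So $q\le C_0$.

Lemma 3.1 now gives $|dw|\le e^{C(1+t)}$, and the volume bound gives $w\le C(1+t)$. The function $U=e^{(n-2)w/2}$ is a supersolution of the conformal Laplacian, so $\min U\ge c\int U\ge e^{-C(1+t)}$. Hence
$$|w|\le C(1+t),\qquad\phi\le C(1+t).\tag{5}$$

We also have $\phi_t\le2\phi+C_0$. If $\phi(x,t_0)<-C_0/2$, then $w(x,t)$ would grow exponentially, contrary to (5). This proves the lower bound.

**Step 2: an integral identity.** Let $n>2k$. Define the measures
$$d\nu=S^{n/2}dv_w=P^{n/2}dv_{g_0},\qquad de=S^{ka}T(d\phi,d\phi)\,dv_w.$$
Then $\partial_td\nu=\frac n2L\phi\,d\nu$, and for Lipschitz $\Phi$,
$$\int\Phi(\phi)L\phi\,d\nu=-\frac1k\int(\Phi'+ka\Phi)\,de.$$
Taking $\Phi=1$ shows that $\int_0^\infty e(M)\,dt<\infty$.

Fix $\eta>0$ and $\kappa\in\{0,\eta\}$. Let $\lambda'=2\lambda+\kappa$ with $\lambda(t_0)=\eta$, and put
$$s=\phi-\lambda,\qquad H=(1-e^{-s})_+,\qquad I=\int H^2d\nu.$$
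On $\{s>0\}$ we have $H+H'=1$ and $H''=-H'$. Therefore
$$I'=\int2HH'(2s-\kappa)\,d\nu-\frac1k\int_{\{s>0\}}\Big[2H'^2+(n-2+2ka)HH'+\frac{nka}2H^2\Big]de.\tag{6}$$
The bracket lies between two positive constants.

First take $\kappa=0$. Then $I'\ge-Ce(M)$, and $I=0$ for large $t$ by (5). Hence $I(t_0)\le C\int_{t_0}^\infty e(M)\,dt$, which tends to $0$ as $t_0\to\infty$. Note that $I(t_0)$ does not depend on $\kappa$.

**Step 3: extinction.** Now take $\kappa=\eta$, so that $2HH'(2s-\eta)\le C_\eta H^2-\eta H$. Lemma 2.3 with $\psi=HS^{ka/2}$ gives
$$\|H\|^2_{L^{2n/(n-2)}(\nu)}\le C\big(e(\{s>0\})+I\big).$$
By (6) and interpolation,
$$I'\le C_\eta I-\eta\|H\|_{L^1(\nu)}-c\|H\|^2_{L^{2n/(n-2)}(\nu)}\le C_\eta I-c_\eta I^{\frac{n+2}{n+4}}.$$
For large $t_0$ this forces $I(t_0+1)=0$. Hence $\phi(\cdot,t_0+1)\le\lambda(t_0+1)\le11\eta$. ∎

## 4. Bubble decomposition

**In §§4–5, $n>2k$.** In particular $|\phi|\le C$.

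**Lemma 4.1.** *Let $\Sigma$ be a finite subset of a closed manifold with admissible background metric, and let $d=d(\cdot,\Sigma)$. An admissible solution $u$ of $S=1$ off $\Sigma$, with finite volume and $e^ud\le C$, extends smoothly across $\Sigma$.*

*Proof.* Lemma 3.1 gives $|du|\le C/d$. Finite volume then implies $e^ud\to0$ at $\Sigma$.

Near $\Sigma$, the functions $-\log d$ and $-\frac12\log d$ are admissible with $P\ge cd^{-2}$, and $-d^{1/2}$ is admissible with $P\ge cd^{-3/2}$. Since $P(u)=o(d^{-2})$, (2) shows that
$$u-\big((-\tfrac12\log d)\oplus(-\log d-\Lambda)\big)$$
has no interior maximum in a fixed small punctured ball. It tends to $-\infty$ at the centre. Letting $\Lambda\to\infty$ gives $e^u\le Cd^{-1/2}$, so $P(u)\le C/d$. Repeating the argument with $-d^{1/2}$ in place of $-\frac12\log d$ gives $u\le C$. Also $u\ge-C$, because $e^{(n-2)u/2}$ is a positive supersolution of the conformal Laplacian.

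Choose $\beta=\bigoplus_{p\in\Sigma}\beta_{p,0}-C$ with $\phi(\beta)\ge0$. By concavity, $u^\tau=(1-\tau)u+\tau\beta$ is a static supersolution of (F), and it tends to $+\infty$ at $\Sigma$. Let $v^\tau$ solve (F) with the smooth admissible initial value $\min_1(u^\tau,\sup u+2)$. This value is uniformly bounded and lies between $u-C\tau$ and $u^\tau$.

The function $(1-\tau)v^\tau+\tau\beta+C'\tau e^{2t}$ is also a supersolution tending to $+\infty$ at $\Sigma$. For large $C'$, comparison gives
$$v^\tau\le u^\tau,\qquad u\le(1-\tau)v^\tau+\tau\beta+C'\tau e^{2t}.$$
So $v^\tau(\cdot,1)\to u$ off $\Sigma$ as $\tau\to0$. By Lemma 3.2, these functions are uniformly bounded in every $C^l$. ∎

Fix $t_j\to\infty$ and write $w=w(t_j)$. We suppress $j$ and pass to subsequences freely. Lemma 3.1, the bound $|w_t|\le C$ and $\int_{t_j-1}^{t_j}\mathcal D\to0$ imply:

$(*)$ *If $w$, or a rescaling of $w$, is locally uniformly bounded above on a connected open set, then a subsequence converges there either locally uniformly to $-\infty$ or smoothly to an admissible solution of $S=1$.*

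A *bubble* is a sequence $(x,r)$ with $r\to0$ at which $w^\sharp\to b_*$ smoothly off a finite set. Two bubbles are *separated* if $r/r'+r'/r+d(x,x')/r\to\infty$.

For mutually separated bubbles $(x_i,r_i)$, $1\le i\le m$, we may assume that all centres, ratios of scales and rescaled relative positions have limits, possibly infinite. Define the *cores*
$$K_0(R)=M\setminus\bigcup_iB(x_i,1/R),\qquad K_i(R)=\overline B(x_i,Rr_i)\setminus\bigcup_{l:\,r_l/r_i\to0}B(x_l,r_i/R).$$
For fixed $R$ they are eventually disjoint. Each $K_i(R)$ with $i\ge1$ has limiting volume at least $\omega-o_R(1)$. So $m$ is bounded, and we choose the subsequence and the family with $m$ maximal.

Put $b_i=b_{x_i,r_i}$ and $\varrho=\min_i(r_i+d(x_i,\cdot))$, with $\varrho=1$ if $m=0$.

**Proposition 4.2.**

1. *For $i\ge1$, the $i$-th rescaling of $w$ converges smoothly to $b_*$ on each $K_i(R)$. On each $K_0(R)$, $w$ converges to $w_\infty$, which is either $-\infty$ or a smooth solution of $S=1$ on $M$. In the second case the convergence is smooth.*
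2. *For $0<\tau<1$, we have $e^w\le C_\tau(1+\sum_ie^{b_i})^{1-\tau}\varrho^{-\tau}$.*
3. *Let $\mathcal I=\{0,\dots,m\}$ if $w_\infty$ is finite, and $\mathcal I=\{1,\dots,m\}$ otherwise. The neck $N(R)=M\setminus\bigcup_{i\in\mathcal I}K_i(R)$ satisfies $\lim_{R\to\infty}\limsup_j\int_{N(R)}e^{nw}=0$.*

*Consequently, with $J_*=\omega(\frac1{n-2k}-\frac1n)$ and $J(-\infty)=0$,*
$$J_\infty=J(w_\infty)+mJ_*.\tag{7}$$

*Proof.* (1) We claim that $e^w\varrho\le C$. Otherwise, rescale at a maximum point $y$ of $e^w\varrho$, with $r=e^{-w(y)}=o(\varrho(y))$. Then $w^\sharp(0)=0$ and $w^\sharp\le o(1)$ on compact sets. By $(*)$ and (K3) we get a bubble separated from all the others, a contradiction. Part 1 now follows from $(*)$ and Lemma 4.1.

(2) We may assume $m\ge1$. We claim that for each $\eta>0$ there is $R$ such that $\{e^w\varrho\ge\eta\}\subset\bigcup_{i=0}^mK_i(R)$ for large $j$.

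Otherwise there are points $y$ in this set outside the cores $K_i(R_j)$, with $R_j\to\infty$. Then $r=\varrho(y)\to0$. The rescalings at $(y,r)$ converge off a finite set to a solution of $S=1$. After stereographic projection, Lemma 4.1 applies on $S^n$, so the limit is round by (K3). By maximality, $r\asymp r_i$ and $d(y,x_i)\le Cr_i$ for some $i$. Also $d(y,x_l)\ge r-r_l\ge cr_i$ whenever $r_l/r_i\to0$. So $y\in K_i(R)$ for a fixed $R$, a contradiction.

Now put
$$B=(1-\tau)\Big(0\oplus\bigoplus_i\hat b_{x_i,r_i}\Big)+\tau\bigoplus_i\beta_{x_i,r_i}.$$
It is admissible, with $P(B)\ge c\tau\varrho^{-2}$. At a maximum of $w-B$, (2) gives $Ce^{2w}\ge c\tau\varrho^{-2}$. So the maximum lies in a fixed core, where $w-B\le C_\tau$.

(3) Take $\tau=1/4$. In the $i$-th rescaling, the terms of the bound for $e^{nw}$ that involve $b_i$ have the form $C(1+|z|^2)^{-3n/4}|z-z_l|^{-n/4}$. The second factor is uniformly bounded in $L^2+L^\infty$. The first has small $L^1\cap L^2$ norm outside $K_i(R)$. The remaining term $C\varrho^{-n/4}$ has small integral outside $K_0(R)$. If $w_\infty=-\infty$, then $e^w\to0$ uniformly on $K_0(R)$.

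Finally, (7) follows because $S$ is bounded. ∎

## 5. A Łojasiewicz inequality at infinity

**Proposition 5.1.** *If $t_j\to\infty$ and $\mathcal D(t_j)>0$, then there are $C$ and $\gamma\in(0,1)$ such that, along a subsequence,*
$$J(w(t_j))-J_\infty\le C\mathcal D(t_j)^{(1+\gamma)/2}.$$

We build an admissible competitor $v$ with the same low modes as $w$ on each core. We bound $J(v)$ from above, and then show that $J(w)\le J(v)+C\mathcal D$.

### Admissible test bubbles

The idea of passing from scalar curvature to $\sigma_k$ by solving an auxiliary equation comes from [STW].

**Lemma 5.2.** *For $(p,\varepsilon)$ as in (K4), there are an admissible $v=v_{p,\varepsilon}$, continuous in $(p,\varepsilon)$, and a function $h=h_{p,\varepsilon}\le v$ with*
$$\int\mu(v)=\omega\le\int e^{nh},\qquad|v-b_{p,\varepsilon}|\le C,\qquad S(v)\ge c.$$
*As $\varepsilon\to0$, uniformly in $p$, we have $\mu(v)e^{-nh}\to1$ uniformly on $M$ and $v^\sharp\to b_*$ in $C^\infty_{loc}$.*

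*Proof.* We first improve the functions $u$ of (K4). Put $U=e^{(n-2)u/2}$ and $q=\frac{n+2}{n-2}$. Normalize the conformal Laplacian $\Box$ by $\Box U=S_1(u)U^q$, and let $U'=\Box^{-1}U^q$. The inequalities
$$\int U'\Box U'\le\|U\|_{q+1}^q\|U'\|_{q+1},\qquad\|U\|_{q+1}^{2q+2}\le\int U'\Box U'\int U\Box U$$
show that the Yamabe quotient of $U'$ is at most that of $U$. The Green function of $\Box$ is comparable to $d^{2-n}$ and is asymptotically Euclidean on the diagonal. So $U'$ has all the properties in (K4), and so does $U''=\Box^{-1}U'^q$.

Moreover,
$$|U'^q-U^q|\le o(1)\,\varepsilon^{-(n+2)/2}(1+d/\varepsilon)^{-n-1}.$$
Integrating against the Green function gives $U''/U'\to1$ uniformly. Replace $U$ by $U''$ and multiply by a constant $1+o(1)$. We may then assume
$$S_1(u)\to1\text{ uniformly},\qquad\int e^{nu}=\omega,\qquad\int U\Box U\le\omega.$$

By (K1), solve
$$P_1(h)=e^{2u-2a(h-u)},\qquad P(v)=e^{2u-2a(v-u)}.$$
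The second equation says that $\mu(v)=e^{nu}$. By (2), $h-u\to0$ uniformly and $v$ depends continuously on $(p,\varepsilon)$. Since $P\le P_1$, (2) also gives $h\le v$. Comparison with $\hat b_{p,\varepsilon}+C$ gives $v\le b_{p,\varepsilon}+C$, and hence $S(v)\ge c$.

Picone's inequality gives
$$\omega\ge\int U\Box U\ge\int P_1(h)U^2=\int e^{-2a(h-u)}e^{nu}.$$
Applying Jensen's inequality twice, we get $\int(h-u)e^{nu}\ge0$ and then $\int e^{nh}\ge\omega$.

By the local elliptic estimates [GW3, Ch], $v^\sharp$ subconverges smoothly to some $v_*$ with
$$b_*\le v_*\le b_*+C,\qquad P(v_*)=e^{2b_*-2a(v_*-b_*)}.$$
For small $\tau>0$, the function $v_*-(1-\tau)b_*$ attains its maximum on $\mathbb R^n$. At that point $P(v_*)\ge(1-\tau)e^{2b_*}$, by (2) and Lemma 2.1. So the maximum is at most $C\tau$. Letting $\tau\to0$ gives $v_*=b_*$. ∎

### Matching the low modes

For each $i\in\mathcal I$, consider the form (3) at the limit metric, on $M$ if $i=0$ and on $S^n$ otherwise. Approximate in $L^2$ a basis of its nonpositive eigenspaces by smooth functions $e_\alpha=e^i_\alpha$ supported in a fixed core. If the approximation is close enough, the $e_\alpha$ are independent and
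$$J''\text{ is coercive in }H^1\text{ on }\Big\{\psi:\int\psi e_\alpha=0\text{ for all }\alpha\Big\}.\tag{8}$$

*Bubbles.* On $S^n$ the form is $\frac{2k}n\int(|d\psi|^2-n\psi^2)$. Its nonpositive space consists of the harmonics of degree at most $1$. It is spanned by the variations of $b_*$ under translation, dilation and addition of a constant.

Let $p=\exp_{x_i}(r_i\xi)$ and $\varepsilon=r_ie^\sigma$. In the $i$-th rescaling, consider the continuous maps
$$(\xi,\sigma,\delta)\mapsto\Big(\int_{S^n}(v_{p,\varepsilon}+\delta-w)e_\alpha\Big)_\alpha.$$
Near $0$ they converge uniformly to a local diffeomorphism fixing $0$. By degree theory they have zeros tending to $0$. This defines
$$v_i=v_{p_i,\varepsilon_i}+\delta_i,\qquad h_i=h_{p_i,\varepsilon_i}+\delta_i,$$
with $v_i-w$ satisfying the constraints in (8). By Lemma 5.2,
$$\int\Big(\frac{\mu(v_i)}{n-2k}-\frac{e^{nh_i}}n\Big)\le\omega\Big(\frac{e^{(n-2k)\delta_i}}{n-2k}-\frac{e^{n\delta_i}}n\Big)\le J_*.\tag{9}$$

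*The regular part.* Suppose $0\in\mathcal I$, and consider the system
$$\mathcal N(V)=\sum_\alpha\lambda_\alpha e_\alpha,\qquad\int(V-w_\infty)e_\alpha=z_\alpha.$$
Its linearization in $(V,\lambda)$ at $(w_\infty,0)$ has index zero in Hölder spaces, and is injective by (8). The analytic implicit function theorem gives solutions $V(z),\lambda(z)$ for small $z$. They satisfy $\nabla_zJ(V(z))=\lambda(z)$.

Choose $z_\alpha=\int(w-w_\infty)e_\alpha\to0$, and put $v_0=h_0=V(z)$ and $\lambda=\lambda(z)$. Then $v_0\to w_\infty$ smoothly, and $v_0-w$ satisfies the constraints. The finite-dimensional Łojasiewicz inequality gives $\gamma\in(0,1)$ with
$$J(v_0)\le J(w_\infty)+C|\lambda|^{1+\gamma}.\tag{10}$$
If $0\notin\mathcal I$, we read $J(v_0)=0$, $\lambda=0$ and $\gamma=1/2$.

### Gluing

If $0\in\mathcal I$ and $m\ge1$, assume that $\varepsilon_1=\max_i\varepsilon_i$. Put $s=c_1\varepsilon_1^{1/2}$, with $c_1$ fixed so small that $v_1\ge v_0+1$ on $\overline B(p_1,s)$. In all other cases put $s=0$.

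**Lemma 5.3.** *Fix $\tau>0$. There are $R_j\to\infty$ and admissible functions $v$ such that $v=v_i$ on $K_i(R_j)$ for $i\in\mathcal I$, $v\le\max_iv_i+C$, $S(v)\ge c$, and*
$$J(v)\le J(v_0)+mJ_*-c_\tau s^{n-2k+\tau}+\mathcal D.$$

*Proof.* If $m=0$, take $v=v_0$. Otherwise write $\mu_i=\mu(v_i)$.

**Step 1: a majorant of small mass.** If $s=0$, put $\rho_0=\max_i\mu_i$.

If $s>0$, choose $\kappa>2a$ with $n\kappa/(\kappa+2)\le n-2k+\tau$. This is possible because the left side equals $n-2k$ at $\kappa=2a$. For a small fixed $\eta>0$, define $r\gg s$ by $r^{\kappa+2}=\eta^2s^\kappa$, and put
$$\rho_0=\max\big((1-\tfrac12\mathbf 1_{B(p_1,r)})\mu_0,\ \mu_1,\dots,\mu_m\big).$$
Outside $\bigcup_iB(p_i,Cs)$ we have $\mu_i\le\mu_0/2$ for all $i\ge1$. So this modification saves mass at least $cr^n$. In both cases,
$$\int\rho_0\le\int\max_i\mu_i-c_\tau s^{n-2k+\tau}.\tag{11}$$

Let $0<\iota\le1/j$. Take a smooth $\rho\ge\rho_0$ with $\int\rho\le\int\rho_0+\iota$, and solve $\mu(G)=\rho$ by (K1). We claim that $G\ge\max_iv_i$. This follows from (2), except for the inequality $G\ge v_0$ when $s>0$.

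In that case put $d=d(p_1,\cdot)$ and $\psi=\eta s^\kappa(d^{-\kappa}-r^{-\kappa})_+$. On $\{s<d<r\}$ we have $\Theta:=\eta s^\kappa d^{-\kappa-2}\ge1/\eta$ and $|d\psi|^2\le C\eta\Theta$. Hence
$$A_{v_0+\psi}=\kappa\Theta\big[\operatorname{diag}(-\kappa-1,1,\dots,1)+O(\eta+r)\big].$$
Since $\kappa+1>(n-k)/k$, this lies outside $\overline\Gamma_k$ for small $\eta$ and large $j$.

Suppose that $v_0+\psi-G$ has a positive maximum on $\{d\ge s\}$.

- It cannot occur at $d=s$, where $G\ge v_1\ge v_0+1$.
- It cannot occur in $\{s<d<r\}$, by (2).
- If it occurs in $\{d\ge r\}$, it is also a positive local maximum of $v_0-G$. Then (2) gives $\mu_0>\rho$ there, which is false.

This proves the claim.

**Step 2: restoring the cores.** Put $\tilde v=\min_\iota(G,\bigoplus_iv_i)+2\iota$. Then
$$\max_iv_i+\iota\le\tilde v\le\min\Big(G,\bigoplus_iv_i\Big)+2\iota.$$
Wherever $G$ contributes to the regularized minimum, $G\le\max_iv_i+C$, and so $S(G)^k=\rho e^{-nG}\ge c$. Lemma 2.1 now gives $S(\tilde v)\ge c$.

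Fix $R$. By separation, $v_i-v_l\to\infty$ on $K_i(2R)$ for $l\ne i$. So $\tilde v-v_i\to0$ there. Choose $\chi_i\ge0$ that vanishes on $K_i(R)$ and equals a positive constant, independent of $j$, near $\partial K_i(2R)$. Take its rescaled $C^2$ norm so small that $v_i+\chi_i$ is admissible with $S\ge1/2$.

Define $v=\min_\iota(\tilde v,v_i+\chi_i)$ on $K_i(2R)$, and $v=\tilde v$ elsewhere. For large $j$, the function $v$ is smooth and admissible, and equals $v_i$ on $K_i(R)$. It satisfies $\max_iv_i\le v\le\tilde v$ and $S(v)\ge c$, with $c$ independent of $R$. Now let $R=R_j\to\infty$ slowly enough.

**Step 3: the energy.** Since $\mathcal E$ is monotone and $\max_ih_i\le v\le G+2\iota$,
$$J(v)\le\int\Big(\frac{\rho_0}{n-2k}-\frac{\max_ie^{nh_i}}n\Big)+C\iota.$$
Each density $\frac{\mu_i}{n-2k}-\frac{e^{nh_i}}n$ is nonnegative, because $\mu_ie^{-nh_i}\to1$ uniformly. Therefore, pointwise,
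$$\frac{\max_i\mu_i}{n-2k}-\frac{\max_ie^{nh_i}}n\le\sum_i\Big(\frac{\mu_i}{n-2k}-\frac{e^{nh_i}}n\Big).$$
Now use (9) and (11), and choose $\iota$ with $C\iota\le\mathcal D$. ∎

### Comparison with the flow

**Lemma 5.4.** $J(w)\le J(v)+C\mathcal D$.

*Proof.* Let $\psi=v-w$ and $w_\sigma=w+\sigma\psi$ for $0\le\sigma\le1$. These functions are admissible, and $S(w_\sigma)\ge c$ by concavity of $\phi$. On the cores they converge smoothly to the same limits as $w$. Since $e^{nw_\sigma}\le e^{nw}+C\sum_ie^{nv_i}$, their neck volumes vanish as in Proposition 4.2, uniformly in $\sigma$.

We claim that, for large $j$ and all $\sigma$,
$$J''(w_\sigma)(\psi,\psi)\ge c\int\psi^2dv_{w_\sigma}.\tag{12}$$
If not, there are $\sigma_j$ and multiples $\tilde\psi$ of $\psi$ with $\int\tilde\psi^2dv_{w_\sigma}=1$ and $J''(w_\sigma)(\tilde\psi,\tilde\psi)\le o(1)$. By (3), $Q_{w_\sigma}(\tilde\psi)$ is bounded. By Lemma 2.3, so is the $L^{2n/(n-2)}$ norm of $\tilde\psi$. Hence no $L^2$ mass is lost in the necks.

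On the cores, $\tilde\psi$ converges weakly in $H^1$ and strongly in $L^2$ to functions $\psi^i$. Points have zero capacity, so these are $H^1$ functions on the closed limit manifolds. They satisfy the constraints in (8), and $\sum_i\|\psi^i\|_2^2=1$. Discarding the nonnegative terms of (3) on the necks gives $\sum_iJ''(\psi^i,\psi^i)\le0$. This contradicts (8) and proves (12).

Taylor's formula now gives
$$J(v)-J(w)\ge\int\big[(S^k-1)\psi+c'(e^{n\psi}-1-n\psi)\big]dv_w.$$
If $x<c'n$, minimizing over $y$ shows that $xy+c'(e^{ny}-1-ny)\ge-x^2/(c'n^2)$. By Proposition 3.4, this applies to $x=S^k-1$ for large $j$. Finally, $(S^k-1)^2\le C(S^k-1)\phi$. ∎

**Lemma 5.5.** *For $0<\tau<1/n$, we have $|\lambda|\le C_\tau(\mathcal D^{1/2}+s^{n-2k-n\tau})$.*

*Proof.* We may assume $0\in\mathcal I$. Then $w\ge-C$, by the inequality $\min U\ge c\int U$ used for (5). Now let $\psi=w-v_0$ and $w_\sigma=v_0+\sigma\psi$. We have $\mathcal N(w)-\mathcal N(v_0)=\mathbf L\psi$, where $\mathbf L=-\operatorname{div}(\mathbf a\nabla)+\mathbf c$ and
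$$\mathbf a=\int_0^1e^{nw_\sigma}T_{w_\sigma}\,d\sigma,\qquad\mathbf c=\int_0^1\big((n-2k)\mu(w_\sigma)-ne^{nw_\sigma}\big)d\sigma.$$
For $k=1$, $e^{2kw}T_w$ is constant. For $k=2$, it is linear in $A_w$ and nonnegative on $\overline\Gamma_2$. Since $A_{w_\sigma}\succeq(1-\sigma)A_{v_0}$, we get $\mathbf a\ge cg_0^{-1}$ on $M$.

Let $d=\min_id(x_i,\cdot)$. Take a cutoff $\zeta$ at scale $s$, equal to $0$ for $d\le s$ and to $1$ for $d\ge2s$. If $m=0$, take $\zeta=d=1$.

On $\{d\ge s/2\}$, Proposition 4.2 gives $e^w\le Cd^{-\tau}$. Hence $\mathbf c\ge-Cd^{-n\tau}$ there. On $\{s\le d\le2s\}$, Lemma 3.1 gives $|dw_\sigma|\le C/s$ and
$$|e^{nw_\sigma}T_{w_\sigma}|\le Cs^{2-2k-(n-2k)\tau},$$
and we also have $|\psi|\le C|\log s|$. Since $\operatorname{div}(e^{nw}T_w\,d\zeta)=e^{nw}\,T_w:\nabla^2_{g_w}\zeta$, it follows that $|[\mathbf L,\zeta]\psi|\le Cs^{-2k-n\tau}$. Moreover $\|\mathcal N(w)\|_1\le C\mathcal D^{1/2}$. So $\Psi=\zeta\psi$ satisfies
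$$\mathbf L\Psi=-\sum_\alpha\lambda_\alpha e_\alpha+E,\qquad\int\Psi e_\alpha=0,\qquad\|E\|_1\le C(\mathcal D^{1/2}+s^{n-2k-n\tau}).$$

Let $q=n/(n-1)$. It suffices to prove $\|\Psi\|_q+|\lambda|\le C\|E\|_1$. If this fails, we can normalize so that $\|\Psi\|_q+|\lambda|=1$ and $\|E\|_1\to0$.

The operator $\mathbf R=(1-\operatorname{div}\mathbf a\nabla)^{-1}$ is uniformly bounded from $L^p$ to $L^{p'}$ when $0\le1/p-1/p'<2/n$. This follows from Nash's heat kernel bound, which uses only the lower bound for $\mathbf a$. Kato's inequality gives
$$|\Psi|\le\mathbf R\big(W|\Psi|+C+|E|\big),\qquad W=1+Cd^{-n\tau},$$
and $W$ is bounded in $L^n$. So $\mathbf RW$ improves the reciprocal exponent by any amount less than $1/n$. Finitely many iterations give $|\Psi|\le C+o_{L^q}(1)$.

Away from the limits of the $x_i$, the coefficients of $\mathbf L$ converge smoothly to those of $\mathcal N'(w_\infty)$. Local elliptic compactness and the last bound show that $\Psi$ subconverges in $L^q(M)$ to a bounded function $\Psi_\infty$. It solves
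$$\mathcal N'(w_\infty)\Psi_\infty=-\sum_\alpha\lambda_{\infty,\alpha}e_\alpha$$
off a finite set, and hence on $M$. The constraints and (8) give $\Psi_\infty=0$, and then $\lambda_\infty=0$. This contradicts the normalization. ∎

*Proof of Proposition 5.1.* Combining (7), (10) and Lemmas 5.3–5.5 gives
$$J(w)-J_\infty\le C\mathcal D+C\mathcal D^{(1+\gamma)/2}+Cs^{(n-2k-n\tau)(1+\gamma)}-cs^{n-2k+\tau}.$$
The exponent $\gamma$ does not depend on $\tau$. Choose $\tau$ so small that $(n-2k-n\tau)(1+\gamma)>n-2k+\tau$. Since $s\to0$ and $\mathcal D$ is bounded, the proposition follows. ∎

## 6. Proof of Theorem A

If $\mathcal D$ vanishes at some time, the flow is stationary from then on. So assume $\mathcal D>0$.

### The case $n>2k$

Put $y(t)=J(w(t))-J_\infty$. We claim that there is $\gamma\in(0,1)$ with $y\le\mathcal D^{(1+\gamma)/2}$ for all large $t$. Otherwise there are $t_j\to\infty$ with $y(t_j)>\mathcal D(t_j)^{(1+1/j)/2}$. Then $\mathcal D(t_j)\to0$, and Proposition 5.1 gives a contradiction.

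Since $y'=-\mathcal D$, we get $y\le Ct^{-(1+\gamma)/(1-\gamma)}$ and $-(y^{\gamma/(1+\gamma)})'\ge c\mathcal D^{1/2}$. As $\phi$ is bounded,
$$\int_t^\infty\|\partial_te^{nw/2}\|_{L^2}\le C\int_t^\infty\mathcal D^{1/2}\le Ct^{-\gamma/(1-\gamma)}.\tag{13}$$
Thus $e^{nw(t)}$ converges in $L^1$, and no sequence of times has a bubble.

By Proposition 4.2 and the lower volume bound, $w(t)$ is bounded in every $C^l$, and its limit solves $S=1$. Interpolation with (13) gives the rate $t^{-\alpha}$ in every $C^l$, for any $\alpha<\gamma/(1-\gamma)$. The same then holds for $w^0=w-\frac1n\log\int e^{nw}$.

### The case $k=2$, $n=3,4$

It suffices to show that $w$ is bounded. Indeed, Lemma 3.2 then gives smooth subconvergence to a solution $w_\infty$ along any sequence of times. The argument of §5 applies with $m=0$ and $v=v_0$. All segments are then $C^2$-close to $w_\infty$, so admissibility, ellipticity and (12) are immediate. We conclude with (13) as before.

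Boundedness was shown in the proof of Lemma 3.3, except when $n=4$ and $M$ is not the conformal sphere. In that case, by Lemma 3.1 and the volume bounds, it suffices to bound $P$.

Suppose $P$ is unbounded. Choose $t_j\to\infty$ and $x_j$ with
$$P(x_j,t_j)=\max_{M\times[0,t_j]}P=r_j^{-2}\to\infty.$$
Rescale at $(x_j,r_j)$ on the interval $[t_j-1,t_j]$. Lemma 3.1 and Proposition 3.4 give
$$P^\sharp\le1,\qquad|dw^\sharp|\le C,\qquad w^\sharp=\tfrac12(\log P^\sharp-\phi)\le C,\qquad\log P^\sharp(0,t)\ge-C.$$

Let $c_j=w^\sharp(0,t_j)$ and $\hat w=w^\sharp-c_je^{2(t-t_j)}$. Then $\hat w_t=2\hat w-\log P^\sharp$. So $\hat w$ is bounded at the origin, and hence locally. It follows that $\int_{t_j-1}^{t_j}\log P^\sharp\,dt\ge-C$ on the unit ball. Since $\mu=P^2$, Jensen's inequality gives
$$\int_{t_j-1}^{t_j}\int_{B(x_j,r_j)}\mu\ge c.$$
On the other hand, $\int|\mu-e^{4w}|\le C(\mathcal D+\mathcal D^{1/2})$, and the integral of this over $[t_j-1,t_j]$ tends to $0$. So no subsequence of $c_j$ tends to $-\infty$.

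Thus $w^\sharp$ and $\phi$ are locally bounded. By Lemma 3.1 and (K3), $w^\sharp$ subconverges to a round unit sphere. This gives $\int\mu\ge\omega$, contrary to (K5). ∎

## 7. Proof of Theorem B

We construct a homogeneous metric on which $L$ has a nonzero drift. A Hopf bifurcation then gives a travelling wave.

**The background.** Identify the Lie algebra of the unit sphere $SU(2)$ with $\mathbb R^3$. Let $R_\theta$ be the rotation by $\theta$ in the $(e_1,e_2)$-plane; it is induced by an inner automorphism. Put
$$H_1=e_1e_3^T+e_3e_1^T,\qquad H_2=e_1e_2^T+e_2e_1^T,\qquad H(\theta)=R_\theta(H_1+H_2)R_\theta^{-1}.$$
Let $h_\theta$ be the left-invariant metric $\exp(2\varepsilon H(\theta))$. On $\mathbb R\times SU(2)\times S^{n-4}$ consider
$$g_\varepsilon=d\theta^2+h_\theta+g',\qquad g'\text{ round with }\operatorname{Ric}_{g'}=2g'.$$
The maps $\Phi_s(\theta,x,y)=(\theta+s,R_sx,y)$ are isometries. So a group of isometries preserving $d\theta$ acts transitively.

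At $\varepsilon=0$, the Schouten tensor $A$ has eigenvalues $\frac1{n-2}(-1,1,\dots,1)$. These lie in $\Gamma_k$ because $n>2k$. Hence $g_\varepsilon$ is admissible for small $\varepsilon$.

**The drift.** Let $\Pi=\nabla^2\theta=\frac12\partial_\theta h_\theta$. It is trace free and supported in the $SU(2)$ block, and $\Pi=\varepsilon\dot H+O(\varepsilon^2)$.

If $\mathcal G$ is the Einstein tensor, then $\mathcal G:\Pi=\operatorname{div}(\mathcal G\nabla\theta)$. This is constant by homogeneity, and it integrates to zero on the compact quotient by $\Phi_1$. Hence $A:\Pi=0$ exactly.

Work at $\theta=0$ in an orthonormal frame. For a left-invariant metric on $SU(2)$ with principal lengths $l_1,l_2,l_3$ of product $1$, the Ricci eigenvalues are $2(l_1^4-(l_2^2-l_3^2)^2)$ and its permutations. So $\operatorname{Ric}(h)=2I+8\varepsilon H+O(\varepsilon^2)$. The $SU(2)$ block of $\operatorname{Ric}(g_\varepsilon)$ is $\operatorname{Ric}(h)-\frac12\partial_\theta^2h+O(\varepsilon^2)$. The corresponding block of $A$ is therefore
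$$A'=\frac{I+\varepsilon E}{n-2}+O(\varepsilon^2),\qquad E=8H-\ddot H=9H_1+12H_2.$$

The mixed entries $A(\partial_\theta,e_i)$ are multiples of $\operatorname{div}_h\Pi$. They are $O(\varepsilon^2)$, because left-invariant symmetric tensors are divergence free for the round metric. Since $\sigma_k$ is even in these entries, dropping them costs $O(\varepsilon^4)$.

Let $A''$ be the complementary block, and expand $\sigma_k=\sum_{i\le3}\sigma_i(A')\sigma_{k-i}(A'')$. Using $\operatorname{tr}\Pi=A':\Pi=0$, we get
$$\frac d{ds}\Big|_{s=0}\sigma_k(A+s\Pi)=\sigma_{k-3}(A'')\operatorname{tr}(A'^2\Pi)+O(\varepsilon^4)=\frac{\sigma_{k-3}(A'')}{(n-2)^2}\,\varepsilon^3\operatorname{tr}(E^2\dot H)+O(\varepsilon^4).$$
Here $\sigma_{k-3}(A'')\ge c>0$, because $n-3>2(k-3)$. Also
$$E^2=\begin{pmatrix}225&0&0\\0&144&108\\0&108&81\end{pmatrix},\qquad\dot H=\begin{pmatrix}-2&0&0\\0&2&1\\0&1&0\end{pmatrix},\qquad\operatorname{tr}(E^2\dot H)=54.$$
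Fix a small $\varepsilon>0$ and put $F=D\log f(A)$. Then $c_0:=F:\Pi>0$.

**The wave.** With background $g_\varepsilon$, the function $w=W(\theta+ct)$ solves (F) exactly when
$$cW'=2W-\log f\big(A-W''d\theta^2-W'\Pi+W'^2(d\theta^2-\tfrac12g_\varepsilon)\big).$$
By homogeneity this ODE is autonomous. It can be solved for $W''$ near the equilibrium $W=\frac12\log f(A)$. Its linearization there is
$$F^{\theta\theta}X''+(c_0-c)X'+2X=0,\qquad F^{\theta\theta}>0.$$
At $c=c_0$, a pair of nonzero eigenvalues crosses the imaginary axis transversally. The Hopf bifurcation theorem gives nonconstant periodic solutions $W$ arbitrarily close to the equilibrium, with $c$ arbitrarily close to $c_0$. Choose one that is admissible and has $c\ne0$, and let $\ell$ be its period.

The solution descends to the quotient by $\Phi_\ell$. This quotient is diffeomorphic to $S^1\times S^3\times S^{n-4}$, because $R_\ell$ is isotopic to the identity. There $g(t)=e^{2w}g_\varepsilon=\Phi_{ct}^*g(0)$ is periodic in $t$. Its volume is constant, so $\phi$ has mean zero, and $g(t)$ solves (1) after the time change of §3. Finally, $\phi=-cW'$ is not constant. ∎
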